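\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gev}{\mathfrak{g}_{\overline{0}}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
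\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GKdim}{GKdim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{On the primitive ideals of basic Lie superalgebras of type II}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be one of the Lie superalgebras $\osp(m|2n)$ with $m\geq3$, $D(2,1;a)$, $G(3)$ or $F(4)$. Musson proved that every primitive ideal of its enveloping algebra is the annihilator of a simple highest weight module. We determine, for arbitrary complex highest weights, when two of these annihilators are equal. The criterion uses only odd reflections and the known primitive spectra of semisimple Lie algebras and of $\osp(1|2n)$. Together with work of Letzter and Musson, this completes the classification of primitive ideals for the basic classical Lie superalgebras. We also give a product formula for associated varieties of simple highest weight modules.
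\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}

For a complex semisimple Lie algebra, Duflo's theorem \cite{D} says that each primitive ideal of the enveloping algebra is the annihilator of a simple highest weight module. To classify primitive ideals is therefore to decide which highest weights give the same annihilator. The answer, due to Joseph, Vogan and others, is in terms of left cells of integral Weyl groups (see \cite{Ja}). In the classical types it is computed by algorithms of Robinson--Schensted type (see \cite{BV1}, \cite{Ga}, \cite{MP}).

\subsection{Questions for superalgebras}
Now let $\g$ be a basic classical Lie superalgebra with Cartan subalgebra $\h$. By a primitive ideal of $\UU\g$ we mean the annihilator of a simple supermodule. Fix a Borel subalgebra, let $L(\lambda)$ be the simple module of highest weight $\lambda-\rho$, and put $J(\lambda)=\Ann_{\UU\g}L(\lambda)$. In 1992 Musson \cite{M1} showed that the map $J:\h^*\to\Prim\UU\g$ is surjective. The remaining half of the classification is to find its fibres.

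\medskip
\textbf{Question A:} For which $\lambda,\mu\in\h^*$ is $J(\lambda)=J(\mu)$?
\medskip

This is harder than for Lie algebras. An atypical central character is shared by infinitely many Weyl group orbits, and a single fibre of $J$ may meet several of them. A related question concerns the size of a module.

\medskip
\textbf{Question B:} What are the associated variety and the Gelfand--Kirillov dimension of $L(\lambda)$?

\subsection{Earlier results}
For superalgebras of type I, Letzter \cite{L} answered Question A by constructing a bijection between $\Prim\UU\g$ and $\Prim\UU\gev$. Musson \cite{M2} described the primitive spectrum of $\osp(1|2n)$. The basic superalgebras that remain are
\begin{equation}\label{list}
\osp(m|2n)\ \ (m\geq3,\ n\geq1),\qquad D(2,1;a),\qquad G(3),\qquad F(4).
\end{equation}
For these, Coulembier and Mazorchuk \cite{CMa} treated two ranges of weights. Strongly typical central characters are handled by Gorelik's equivalence \cite{Go}. Generic weights, which lie far from the walls of the Weyl chambers, are handled by star actions built from odd reflections.

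Later Coulembier \cite{C} characterized the inclusions $J(\lambda)\subseteq J(\mu)$ by chains of composition factors of twisted simple modules (see also \cite{CMu}, \cite{CC}). We recall his result as Theorem \ref{thm order}, and we rely on it. Applying it directly to Question A requires the irreducible characters in category $\OO$ for $\g$, and a search through chains of unspecified length. To our knowledge, no general description of the fibres free of this input has been given for the superalgebras \eqref{list}. For recent work on Gelfand--Kirillov dimensions in the super setting, see \cite{Ji}.

\subsection{Main results}
Let $\g$ be in the list \eqref{list}. Then $\gev=\fk_1\oplus\fk_2$, where $\fk_2$ is $\fsp(2n)$ in the first case and $\fsl(2)$ in the others. Accordingly $\h=\h_1\oplus\h_2$. Let $\fm_i\supseteq\fk_i$ be the following subalgebras of $\g$:
\[
\begin{array}{c|ccccc}
\g&\osp(2d|2n)&\osp(2d+1|2n)&D(2,1;a)&G(3)&F(4)\\ \hline
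\fm_1=\fk_1&\fso(2d)&\fso(2d+1)&\fsl(2)\times\fsl(2)&G_2&\fso(7)\\
\fm_2&\fsp(2n)&\osp(1|2n)&\fsl(2)&\osp(1|2)&\fsl(2)
\end{array}
\]
For $\lambda\in\h^*$, let $L_i(\lambda)$ be the simple $\fm_i$-module of highest weight $\lambda|_{\h_i}-\rho_{\fm_i}$. Define
\[
\lambda\sim_i\mu\quad\Longleftrightarrow\quad
\lambda|_{\h_{3-i}}=\mu|_{\h_{3-i}}\ \text{ and }\ \Ann_{\UU\fm_i}L_i(\lambda)=\Ann_{\UU\fm_i}L_i(\mu).
\]
Each $\fm_i$ is a semisimple Lie algebra or $\osp(1|2n)$, so both relations are known by the results above.

We take highest weights for $\g$ with respect to the distinguished Borel subalgebra. For an isotropic root $\beta$, put
\[
r_\beta\lambda=\begin{cases}\lambda+\beta&\text{if }(\lambda,\beta)=0,\\ \lambda&\text{otherwise.}\end{cases}
\]
This is a bijection of $\h^*$. Let $R=r_{\beta_k}\cdots r_{\beta_1}$, where $\beta_1,\dots,\beta_k$ are the roots listed in Table \ref{table}. Our answer to Question A is as follows.

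\begin{thm}\label{thm main}
Let $\g$ be in the list \eqref{list}, and let $\lambda,\mu\in\h^*$. Then $J(\lambda)=J(\mu)$ if and only if there exists $\xi\in\h^*$ such that
\[
\lambda\sim_1\xi\qquad\text{and}\qquad R\xi\sim_2R\mu.
\]
\end{thm}

No integrality, regularity or typicality is assumed. The theorem gives a complete invariant of a primitive ideal. Write $W$ for the Weyl group of $\gev$.

\begin{cor}\label{cor invariant}
Let $S(\lambda)$ be the finite set formed by the $\sim_2$-classes of the weights $R\xi$ with $\xi\sim_1\lambda$. The distinct sets $S(\lambda)$ partition $\h^*/{\sim_2}$, and $J(\lambda)\mapsto S(\lambda)$ is a bijection from $\Prim\UU\g$ onto the set of parts. Every fibre of $J$ has at most $|W|$ elements.
\end{cor}

The same data reduce Question B to $\fm_1$ and $\fm_2$. We write $\VV$ for the associated variety of a module, taken over the even part.

\begin{thm}\label{thm variety}
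For all $\lambda\in\h^*$ we have $\VV(L(\lambda))=\VV(L_1(\lambda))\times\VV(L_2(R\lambda))$ in $\fk_1^*\times\fk_2^*$. In particular,
\[
\GKdim L(\lambda)=\GKdim L_1(\lambda)+\GKdim L_2(R\lambda).
\]
\end{thm}

\subsection{Method of proof}
The strategy comes from Sherman's work on the Cartan--Helgason theorem \cite{Sh}, which extends Serganova's treatment of integrability \cite{Se}. In those papers the difficulty is that the principal roots, i.e.~the simple roots of the even root system, do not all belong to one base. It is overcome by reflecting in odd (or singular) roots until a given principal root, or half of it, is simple. One follows the highest weight along the way, and then tests integrability in rank one.

We do this for all the principal roots of $\fk_i$ at once, and we test annihilators in place of integrability. The resulting condition is sufficient by a standard argument, close to those in \cite{CMa}. The new point is that it is necessary. Coulembier's theorem presents a fibre of $J$ as a strongly connected component of a directed graph. Some edges of this graph can be seen inside $\fm_1$ or $\fm_2$, while the others depend on the characters of $\g$. We show that an edge of the second kind never joins two weights in the same fibre. The reason is that the Weyl groups of $\fk_1$ and $\fk_2$ provide commuting nonnegative matrices, which must share their Perron eigenvectors. Perron--Frobenius theory was applied to cells earlier by Kildetoft and Mazorchuk \cite{KM}.

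\subsection{Consequences}
For the exceptional superalgebras and for $\osp(m|2)$, each fibre consists of one or two $\sim_1$-classes, which we give in Corollary \ref{cor sl2}. In general the fibres need not look like those of $\gev$. In Example \ref{example six} we find a fibre for $\osp(5|4)$ made of six integral weights, a size which does not occur among integral weights of $\fso(5)\times\fsp(4)$.

Our results concern equalities of primitive ideals. For strict inclusions we do not go beyond \cite{C}.

\subsection{Outline}
Section 2 constructs two parabolic subalgebras and the reflections that connect them. Section 3 studies annihilators and proves the results stated above. Section 4 lists the reflections for each $\g$ and computes fibres.

\section{Parabolic subalgebras and reflections}

We work over $\C$, and $\g$ is in the list \eqref{list}. Modules are $\Z/2$-graded, and we identify a simple module with its parity shift. We abbreviate $A=\UU\g$ and $U=\UU\gev$.

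\subsection{Root systems}
Let $\Delta$ be the set of roots of $\g$, and let $(-,-)$ be the form on $\h^*$ induced by a nondegenerate invariant form on $\g$. We use the following coordinates (see \cite{M3}).
\begin{enumerate}
\item For $\osp(m|2n)$ put $d=\lfloor m/2\rfloor$. The factors $\fso(m)$ and $\fsp(2n)$ have their usual coordinates $\epsilon_1,\dots,\epsilon_d$ and $\delta_1,\dots,\delta_n$. The odd roots are $\pm\delta_i\pm\epsilon_j$, along with $\pm\delta_i$ when $m$ is odd.
\item For $D(2,1;a)$, the simple roots of $\fk_1$ are $2\epsilon_1,2\epsilon_2$, and that of $\fk_2$ is $2\delta$. The odd roots are $\pm\delta\pm\epsilon_1\pm\epsilon_2$.
\item For $G(3)$, let $\gamma_j$ be the short root of $G_2$ of height $j$, for $j=1,2,3$. The simple root of $\fk_2$ is $2\delta$. The odd roots are $\pm\delta$ and $\pm\delta\pm\gamma_j$.
\item For $F(4)$, the factor $\fso(7)$ has coordinates $\epsilon_1,\epsilon_2,\epsilon_3$, and the simple root of $\fk_2$ is $\delta$. The odd roots are $(\pm\delta\pm\epsilon_1\pm\epsilon_2\pm\epsilon_3)/2$.
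\end{enumerate}
In every case, a root which is nonzero on both $\h_1$ and $\h_2$ is odd and isotropic. Let $\Pi_i$ be the standard set of simple roots of $\fk_i$. Then $\Pi=\Pi_1\sqcup\Pi_2$ is the set of \emph{principal roots}, and $W=W_1\times W_2$, where $W_i$ is generated by the $s_\alpha$ with $\alpha\in\Pi_i$.

\subsection{Two parabolic subalgebras}\label{section parabolics}
Choose $z_1\in\h_2$ and $z_2\in\h_1$, on which all roots take real values, such that:
\begin{enumerate}
\item[(a)] the roots in $\Pi_{3-i}$ are positive on $z_i$;
\item[(b)] a root that vanishes on $z_i$ vanishes on all of $\h_{3-i}$;
\item[(c)] the numbers $t_\beta=-\beta(z_1)/\beta(z_2)$, for the roots $\beta$ with $\beta(z_1)>0>\beta(z_2)$, are distinct.
\end{enumerate}
Table \ref{table} contains such a choice. The negative, zero and positive eigenvalues of $\ad z_i$ give a decomposition
\[
\g=\fu_i^-\oplus\fl_i\oplus\fu_i.
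\]
From (b) and the lists of roots we read off $\fl_i=\fm_i\oplus\h_{3-i}$, with $\h_{3-i}$ central.

\subsection{Odd reflections}
Number the roots in (c) as $\beta_1,\dots,\beta_k$, in increasing order of $t_\beta$. For $t>0$ different from all the $t_{\beta_j}$, the set
\[
\Delta^+(t)=\{\beta\in\Delta:\beta(z_1+tz_2)>0\}
\]
is a positive system, and it contains $\Pi$. Let $\fb_1$ be the Borel subalgebra obtained for small $t$, and $\fb_2$ the one obtained for large $t$. Then $\fb_1$ is the distinguished Borel subalgebra, and
\[
\fu_i\subseteq\fb_i\subseteq\fl_i\oplus\fu_i.
\]
Write $\rho_{\fb_i}$ for the Weyl vector of $\fb_i$. Thus $L(\lambda)$ has $\fb_1$-highest weight $\lambda-\rho_{\fb_1}$.

\begin{lemma}\label{lemma reflection}
The $\fb_2$-highest weight of $L(\lambda)$ is $R\lambda-\rho_{\fb_2}$.
\end{lemma}

\begin{proof}
For $t$ slightly below $t_{\beta_j}$, the root $\beta_j$ has the smallest value on $z_1+tz_2$ among all positive roots, so it is simple. As $t$ passes $t_{\beta_j}$, the only change is that $\beta_j$ is replaced by $-\beta_j$. This is the odd reflection in $\beta_j$.

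Recall the effect of the odd reflection in a simple isotropic root $\beta$ (see \cite{Se}, \cite{M3}). The Weyl vector $\rho$ satisfies $(\rho,\beta)=0$ and becomes $\rho+\beta$. The highest weight $\eta$ of a simple module is unchanged if $(\eta,\beta)=0$, and becomes $\eta-\beta$ otherwise. Hence $\eta+\rho$ becomes $r_\beta(\eta+\rho)$.
\end{proof}

\begin{remark}
For $\osp(m|2n)$ the $\beta_j$ are the roots $\delta_p-\epsilon_q$. On the centre of $\fgl(d)\times\fgl(n)\subseteq\gev$ they restrict to a single root, of multiplicity $(0|dn)$. In this sense $R$ is an analogue of one singular reflection of \cite{Sh}.
\end{remark}

\subsection{Top components}
For $L=L(\lambda)$, let $d_i(L)$ be the value of its $\fb_i$-highest weight on $z_i$. All eigenvalues of $z_i$ on $L$ lie in $d_i(L)-\R_{\geq0}$. Let $L^{(i)}$ be the eigenspace for $d_i(L)$.

\begin{lemma}\label{lemma top}
The $\fl_i$-module $L^{(i)}$ is simple. Over $\fm_1$ and $\fm_2$ respectively, we have $L(\lambda)^{(1)}\cong L_1(\lambda)$ and $L(\lambda)^{(2)}\cong L_2(R\lambda)$. Moreover,
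\begin{align*}
\Ann_{\UU\fl_1}L(\lambda)^{(1)}=\Ann_{\UU\fl_1}L(\mu)^{(1)}&\iff\lambda\sim_1\mu,\\
\Ann_{\UU\fl_2}L(\lambda)^{(2)}=\Ann_{\UU\fl_2}L(\mu)^{(2)}&\iff R\lambda\sim_2R\mu.
\end{align*}
\end{lemma}

\begin{proof}
A nonzero $\fl_i$-submodule $N\subseteq L^{(i)}$ is killed by $\fu_i$. Hence $L=AN=\UU\fu_i^-\cdot N$, and comparing eigenvalues of $z_i$ gives $N=L^{(i)}$. So $L^{(i)}$ is simple, and it contains the $\fb_i$-highest weight vector.

The difference between $\rho_{\fb_i}$ and the Weyl vector of $\fl_i$ is half the supertrace of the action on $\fu_i$. This supertrace vanishes on $[\fl_i,\fl_i]\supseteq\h_i$, so $\rho_{\fb_i}|_{\h_i}=\rho_{\fm_i}$. With Lemma \ref{lemma reflection}, this identifies the two modules. Finally, $\Ann_{\UU\fl_i}L^{(i)}$ determines, and is determined by, $\Ann_{\UU\fm_i}L^{(i)}$ together with the character by which $\h_{3-i}$ acts.
\end{proof}

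\section{Annihilators}

\subsection{Characters}
Let $\OO(\gev)$ be the BGG category of $\gev$ for the simple roots $\Pi$, and let $\OO$ be the category of $\g$-modules whose restriction lies in $\OO(\gev)$. The simple objects of $\OO$ are the $L(\lambda)$. Let $M(\eta)$ be the Verma module \emph{over $\gev$} of highest weight $\eta-\rho_{\gev}$, and let $\chi_\eta$ be its central character. For $N$ in $\OO(\gev)$ or $\OO$, set
\[
[N]=D\cdot\ch N,\qquad D=\prod_{\beta}(e^{\beta/2}-e^{-\beta/2}),
\]
where $\beta$ runs over the positive even roots. Then $[M(\eta)]=e^\eta$, so $N\mapsto[N]$ identifies the Grothendieck group of $\OO(\gev)$ with the group ring $\Z[\h^*]$. The group $W$ acts on this ring by $we^\eta=e^{w\eta}$. The elements $[L(\lambda)]$ are linearly independent, as one sees from their highest weights.

\subsection{Twisting}
Fix $\alpha\in\Pi$, and an $\fsl(2)$-triple $e,h_\alpha,f$ in $\gev$ for this root. The operator $\ad f$ is locally nilpotent on $A$, so we may localize at the powers of $f$. If $f$ acts injectively on a $\g$-module $N$, then $N$ embeds in its localization $N_f$. Let $T_\alpha N$ be the module $N_f/N$, twisted by the automorphism
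\[
\theta=\exp(\ad e)\exp(-\ad f)\exp(\ad e).
\]
This is Arkhipov's twisting functor. The one fact we quote about it is that $T_\alpha N\in\OO$ whenever $N\in\OO$ (see \cite{AS} and Sec.~5 of \cite{CMa}). If $\alpha\in\Pi_i$, the same definition makes sense for $\fl_i$-modules.

\begin{lemma}\label{lemma twist ann}
Let $N$ be a module over $\g$, or over $\fl_i$ where $\alpha\in\Pi_i$, on which $f$ acts injectively. Then $\Ann N\subseteq\Ann T_\alpha N$.
\end{lemma}

\begin{proof}
Let $a\in\Ann N$ and $p\geq0$. We have $f^qa=\sum_j\binom{q}{j}(\ad f)^j(a)f^{q-j}$, where the elements $(\ad f)^j(a)$ lie in $\Ann N$ and vanish for large $j$. Hence $f^qaf^{-p}\in\Ann N$ for large $q$, and so $a$ kills $f^{-p}N$. Thus $\Ann N$ kills $N_f$. It remains to note that every two-sided ideal is stable under $\theta$.
\end{proof}

\begin{lemma}\label{lemma positivity}
Let $L=L(\lambda)$. Either $(1+s_\alpha)[L]=0$, or $f$ acts injectively on $L$ and $(1+s_\alpha)[L]=[L]+[T_\alpha L]$.
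\end{lemma}

\begin{proof}
The vectors killed by a power of $f$ form a submodule, so $f$ is locally nilpotent or injective on $L$. In the first case $L$ is a sum of finite-dimensional modules over our $\fsl(2)$, and $\ch L$ is $s_\alpha$-invariant. As $s_\alpha D=-D$, we get $s_\alpha[L]=-[L]$.

In the second case, $L_f$ has finite-dimensional weight spaces because $L$ and $T_\alpha L$ do. Since $f$ is bijective on $L_f$, we have $(1-e^{-\alpha})\ch L_f=0$. Therefore $D\ch(L_f/L)=-[L]$. Now $\ch T_\alpha L=s_\alpha\ch(L_f/L)$, which gives $[T_\alpha L]=s_\alpha[L]$.
\end{proof}

It follows that there are unique nonnegative integers $m_\alpha(\mu,\lambda)$ with
\begin{equation}\label{eqn matrix}
(1+s_\alpha)[L(\lambda)]=\sum_\mu m_\alpha(\mu,\lambda)[L(\mu)].
\end{equation}

\begin{definition}
Let $\Gamma$ be the directed graph on $\h^*$ with an edge $\lambda\to\mu$ labelled $\alpha$ whenever $m_\alpha(\mu,\lambda)>0$. Paths are directed and may have length zero. A \emph{$\Pi_i$-path} is a path all of whose labels lie in $\Pi_i$.
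\end{definition}

\subsection{Harish-Chandra bimodules}
We recall some facts about $\gev$. By a Harish-Chandra bimodule we mean a $U$-bimodule of finite length on which the adjoint action is locally finite. For a finite-dimensional $\gev$-module $E$ and a bimodule $X$, we make $X\otimes E$ a bimodule by
\[
a(x\otimes v)=ax\otimes v,\qquad (x\otimes v)y=xy\otimes v-x\otimes yv\qquad(y\in\gev).
\]
This operation is exact and preserves Harish-Chandra bimodules. For $\gev$-modules $M,N$, let $\LL(M,N)$ be the bimodule of $\ad$-finite linear maps $M\to N$.

Let $P$ be the weight lattice of $\gev$. For a coset $\Lambda\in\h^*/P$, a subscript $\Lambda$ indicates the subcategory of modules with weights in $\Lambda$. Each coset contains a weight $\nu$ which is dominant and regular, meaning that $\nu(h_\beta)\notin\Z_{\leq0}$ for all positive even roots $\beta$. Such a weight has trivial stabilizer in $W$.

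\begin{enumerate}
\item[(H1)] (Thm.~5.9 of \cite{BG}.) Let $\nu\in\Lambda$ be dominant and regular. Then $\LL(M(\nu),-)$ and $-\otimes_UM(\nu)$ are inverse equivalences between $\OO(\gev)_\Lambda$ and the category of Harish-Chandra bimodules killed on the right by $\ker\chi_\nu$.

\item[(H2)] (See Ch.~6 of \cite{Ja} and Sec.~1 of \cite{BV2}.) Let $\eta-\kappa\in P$, and let $M(\eta)^\vee$ be the dual Verma module. The principal series $X(\eta,\kappa)=\LL(M(\kappa),M(\eta)^\vee)$ is a Harish-Chandra bimodule with right central character $\chi_\kappa$. In the Grothendieck group we have, for $w\in W$,
\[
[X(w\eta,w\kappa)]=[X(\eta,\kappa)],\qquad
[X(\eta,\kappa)\otimes E]=\sum_{\tau}\dim E_\tau\,[X(\eta,\kappa-\tau)].
\]
\end{enumerate}

Since $A$ is $\ad$-finite over $\gev$, the space $\LL(M(\nu),N)$ is a graded $(A,U)$-bimodule for $N\in\OO$. The unit and counit in (H1) are $A$-linear. So (H1) also identifies $\OO_\Lambda$ with the category of graded $(A,U)$-bimodules that are Harish-Chandra over $U$ and are killed on the right by $\ker\chi_\nu$. This form of the equivalence is due to Chen and Coulembier \cite{CC}. As $\Delta\subseteq P$, each $L(\lambda)$ lies in some $\OO_\Lambda$.

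\subsection{The inclusion order}
The next theorem is Coulembier's description of the primitive spectrum \cite{C}. We need it for all of $\h^*$, and include a proof along the lines of \cite{V} and \cite{CC}.

\begin{thm}\label{thm order}
We have $J(\lambda)\subseteq J(\mu)$ if and only if $\Gamma$ contains a path from $\lambda$ to $\mu$.
\end{thm}

\begin{proof}
A path gives an inclusion by Lemmas \ref{lemma twist ann} and \ref{lemma positivity}. Conversely, suppose that $I=J(\lambda)$ is contained in $J(\mu)$. Choose dominant regular weights $\nu,\nu'$ in the cosets of $L(\lambda),L(\mu)$ respectively, and put
\[
X=\LL(M(\nu),L(\lambda)),\qquad X'=\LL(M(\nu'),L(\mu)).
\]
By (H1) these are simple $(A,U)$-bimodules, with left annihilators $I$ and $J(\mu)$.

Choose finite-dimensional, graded, $\ad$-stable subspaces $V\subseteq X$ and $V'\subseteq X'$ with $VU=X$ and $V'\neq0$. We have maps of $(A,U)$-bimodules
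\begin{align*}
A/I&\to\Hom_\C(V,X)=X\otimes V^*,& a&\mapsto(v\mapsto av),\\
(A/I)\otimes V'&\to X',& a\otimes v&\mapsto av.
\end{align*}
The first is injective because $VU=X$. The second is well defined because $IX'=0$, and surjective because $X'$ is simple. Thus $X'$ is a composition factor of $X\otimes E$, where $E=V^*\otimes V'$.

Let $Y$ be the summand of $X\otimes E$ with generalized right central character $\chi_{\nu'}$. Filter $Y$ by the sub-bimodules $Y(\ker\chi_{\nu'})^j$. By (H1), the associated graded bimodule is $\LL(M(\nu'),N)$ for some $N\in\OO$, and $L(\mu)$ is a composition factor of $N$.

We compute $[N]$. Write $[L(\lambda)]=\sum_\eta n_\eta e^\eta$. Then $[X]=\sum_\eta n_\eta[X(\eta,\nu)]$ by (H1), so (H2) gives
\[
[Y]=\sum_{w\in W}\sum_\eta c_wn_\eta[X(\eta,w\nu')]
=\sum_{w\in W}\sum_\eta c_wn_\eta[X(w^{-1}\eta,\nu')],
\]
where $c_w=\dim E_{\nu-w\nu'}$. Using (H1) for $\nu'$, we obtain
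\[
[N]=\sum_{w\in W}c_w\,w^{-1}[L(\lambda)].
\]
By \eqref{eqn matrix}, the span of the $[L(\xi)]$ with $\xi$ reachable from $\lambda$ is $W$-stable. It therefore contains $[N]$. By linear independence, $\mu$ is reachable from $\lambda$.
\end{proof}

\subsection{Reduction to the Levi subalgebras}
The first of the following two lemmas is standard.

\begin{lemma}\label{lemma sufficient}
Let $L,L'\in\OO$ be simple. If $L^{(i)}$ and $L'^{(i)}$ have the same annihilator in $\UU\fl_i$, then $L$ and $L'$ have the same annihilator in $A$.
\end{lemma}

\begin{proof}
Let $\pr:A\to\UU\fl_i$ be the projection along $\fu_i^-A+A\fu_i$. For $b\in A$ and $v\in L^{(i)}$, the component of $bv$ in the eigenspace $L^{(i)}$ is $\pr(b)v$. For homogeneous $a\in A$, the submodule $AaAL^{(i)}=AaL$ is zero if $aL=0$, and is $L$ otherwise. Hence
\[
aL=0\iff\pr(AaA)\subseteq\Ann_{\UU\fl_i}L^{(i)}.
\]
The same holds for $L'$.
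\end{proof}

\begin{lemma}\label{lemma closed path}
If $\lambda$ and $\mu$ lie on a closed $\Pi_i$-path, then $L(\lambda)^{(i)}$ and $L(\mu)^{(i)}$ have the same annihilator in $\UU\fl_i$.
\end{lemma}

\begin{proof}
Consider an edge labelled $\alpha\in\Pi_i$ between distinct weights, and let $L,L'$ be the simple modules at its source and target. By Lemma \ref{lemma positivity}, $L'$ is a composition factor of $T_\alpha L$.

The element $z_i$ commutes with $f$ and is fixed by $\theta$. So for each $c\in\C$, the $c$-eigenspace of $z_i$ on $T_\alpha L$ is the $\fl_i$-module obtained by applying $T_\alpha$ to the $c$-eigenspace on $L$. In particular,
\[
d_i(L')\in d_i(L)-\R_{\geq0}.
\]
If $d_i(L')=d_i(L)$, then $L'^{(i)}$ is a subquotient of $T_\alpha(L^{(i)})$. In that case Lemma \ref{lemma twist ann} gives $\Ann L^{(i)}\subseteq\Ann L'^{(i)}$.

Along a closed $\Pi_i$-path, $d_i$ must therefore be constant. The annihilators of the top components then increase weakly along the path, so they are constant too.
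\end{proof}

\subsection{Commuting nonnegative matrices}
It remains to produce closed $\Pi_i$-paths.

\begin{lemma}\label{lemma perron}
Let $C$ be a finite set, and let $B_1,B_2$ be commuting $C\times C$ matrices with nonnegative real entries and positive diagonal. Let $\Gamma_i$ be the graph with an edge $x\to y$ whenever $B_i(y,x)>0$. Suppose that $\Gamma_1\cup\Gamma_2$ is strongly connected. Then:
\begin{enumerate}
\item for all $x,y\in C$ there is a vertex $\xi$ with a path from $x$ to $\xi$ in $\Gamma_1$ and a path from $\xi$ to $y$ in $\Gamma_2$;
\item if $\Gamma_i$ contains a path from $x$ to $y$, then it contains one from $y$ to $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $B_2B_1$ is positive in every position where $B_1$ or $B_2$ is, and this includes the diagonal. By strong connectivity, $B=(B_2B_1)^q$ has only positive entries for large $q$. Since $B=B_2^qB_1^q$, part (1) follows.

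By Perron's theorem, the spectral radius of $B$ is a simple eigenvalue, and it has a right eigenvector $v$ and a left eigenvector $u$ with positive entries. As $B_i$ commutes with $B$, we have $B_iv=cv$ and $uB_i=c'u$ for some scalars $c,c'$. Computing $uB_iv$ in two ways shows that $c=c'$.

Give the edge $x\to y$ of $\Gamma_i$ the positive weight $u_yB_i(y,x)v_x$. At each vertex $x$, the outgoing edges have total weight $cu_xv_x$, and so do the incoming edges. Summing over a subset $S\subseteq C$, we see that the edges leaving $S$ have the same total weight as those entering $S$.

Now let $S$ be the set of vertices reachable from $y$ in $\Gamma_i$. No edge leaves $S$, hence none enters it. Any path ending at $y$ must then start in $S$, which proves (2).
\end{proof}

\subsection{The fibres of $J$}

\begin{lemma}\label{lemma finite}
Every fibre of $J$ is finite.
\end{lemma}

\begin{proof}
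Let $Z$ be the centre of $U$. As $L(\lambda)$ has finite length over $U$, the ideal $J(\lambda)\cap Z$ has finite codimension in $Z$. Suppose that $J(\mu)=J(\lambda)$. Then $Z$ acts on the highest weight vector of $L(\mu)$ by $\chi_\eta$, where $\eta=\mu-\rho_{\fb_1}+\rho_{\gev}$, and this character vanishes on $J(\lambda)\cap Z$. Only finitely many $\eta$ have this property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
If $\xi$ exists, then $J(\lambda)=J(\xi)=J(\mu)$ by Lemmas \ref{lemma top} and \ref{lemma sufficient}.

For the converse, put $I=J(\lambda)=J(\mu)$, and let $C$ be the finite set $J^{-1}(I)$. Let $K$ be the real span of the $[L(\eta)]$ with $J(\eta)\supseteq I$, and $K'$ the span of those with $J(\eta)\supsetneq I$. Annihilators increase weakly along edges of $\Gamma$, so $K$ and $K'$ are $W$-stable. The quotient $K/K'$ has a basis indexed by $C$, in which $1+s_\alpha$ has the matrix $(m_\alpha(y,x))_{x,y\in C}$. Let $B_i$ be the matrix of
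\[
1+\sum_{\alpha\in\Pi_i}(1+s_\alpha)\in\R[W_i]
\]
on $K/K'$. These matrices are nonnegative with positive diagonal, and they commute because $W=W_1\times W_2$. Apart from loops, the graph $\Gamma_i$ of Lemma \ref{lemma perron} consists of the edges of $\Gamma$ within $C$ whose labels lie in $\Pi_i$.

By Theorem \ref{thm order}, there is a path in $\Gamma$ from any element of $C$ to any other, and such a path stays in $C$. Hence Lemma \ref{lemma perron} applies. It gives $\xi\in C$ such that $\lambda$ and $\xi$ lie on a closed $\Pi_1$-path, while $\xi$ and $\mu$ lie on a closed $\Pi_2$-path. By Lemmas \ref{lemma closed path} and \ref{lemma top}, we have $\lambda\sim_1\xi$ and $R\xi\sim_2R\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor invariant}]
By Lemmas \ref{lemma top} and \ref{lemma sufficient}, sending the class of $R\mu$ to $J(\mu)$ defines a map $\h^*/{\sim_2}\to\Prim\UU\g$. It is surjective by Musson's theorem. Theorem \ref{thm main} says that its fibre over $J(\lambda)$ is $S(\lambda)$.

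The central characters of $\fm_i$ separate the $W_i$-orbits in $\h_i^*$ (see \cite{M3} for $\osp(1|2n)$). So a $\sim_i$-class has at most $|W_i|$ elements, and a fibre of $J$ has at most $|W_1||W_2|$.
\end{proof}

\subsection{Associated varieties}
Let $N$ be a finitely generated module over a Lie algebra $\fk$. Its associated variety $\VV(N)\subseteq\fk^*$ is the support of the graded module attached to a good filtration, and has dimension $\GKdim N$. It can only shrink on passing to a subquotient. It is unchanged by tensoring with a nonzero finite-dimensional module, and it takes outer tensor products to products.

\begin{proof}[Proof of Theorem \ref{thm variety}]
Put $L=L(\lambda)$, and let $\fk$ be one of $\fk_1$, $\fk_2$, $\gev$. Let $N,N'$ be nonzero, finitely generated, graded $\fk$-submodules of $L$. Since $AN=L$, there is a finite-dimensional $\ad$-stable subspace $E\subseteq A$ with $N'\subseteq EN$. As $EN$ is a quotient of $E\otimes N$, we get $\VV(N')\subseteq\VV(N)$. By symmetry the two varieties are equal.

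Now choose a simple graded $\gev$-submodule of $L$. It has the form $N_1\boxtimes N_2$, where $N_i$ is a simple highest weight $\fk_i$-module. Taking $\fk=\gev$ gives $\VV(L)=\VV(N_1)\times\VV(N_2)$. Taking $\fk=\fk_i$ gives $\VV(N_i)=\VV(L^{(i)})$. We conclude by Lemma \ref{lemma top}.
\end{proof}

\section{Explicit computations of the fibres}

\subsection{Table of reflections}
Table \ref{table} gives $z_1$ by its $\delta$-coordinates, $z_2$ by its $\epsilon$- or $\gamma$-coordinates, and the resulting sequence of roots. Conditions (a) and (b) of Section \ref{section parabolics} are immediate from the lists of roots. Condition (c), and the order of the roots, follow from the values of $t_\beta$. These are $(d+1)^{n-i}/(d+1-j)$ for the root $\delta_i-\epsilon_j$ of $\osp(m|2n)$. For $D(2,1;a)$, $G(3)$ and $F(4)$ they are, respectively,
\[
\tfrac13,\ 1;\qquad\tfrac13,\ \tfrac12,\ 1;\qquad\tfrac17,\ \tfrac15,\ \tfrac13,\ 1.
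\]

\begin{table}[ht]
\caption{}\label{table}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
$\g$ & $z_1$; $z_2$ & $\beta_1,\dots,\beta_k$\\
\hline
$\osp(m|2n)$ & $\delta_i=(d+1)^{n-i}$; & $\delta_n-\epsilon_1,\dots,\delta_n-\epsilon_d,$\\
 & $\epsilon_j=d+1-j$ & $\delta_{n-1}-\epsilon_1,\dots,\delta_{n-1}-\epsilon_d,\ \dots,\ \delta_1-\epsilon_d$\\
\hline
$D(2,1;a)$ & $\delta=1$; $\epsilon=(2,1)$ & $\delta-\epsilon_1-\epsilon_2,\ \delta-\epsilon_1+\epsilon_2$\\
\hline
$G(3)$ & $\delta=1$; $\gamma_j=j$ & $\delta-\gamma_3,\ \delta-\gamma_2,\ \delta-\gamma_1$\\
\hline
$F(4)$ & $\delta=1$; & $\frac12(\delta-\epsilon_1-\epsilon_2-\epsilon_3),\ \frac12(\delta-\epsilon_1-\epsilon_2+\epsilon_3),$\\
 & $\epsilon=(4,2,1)$ & $\frac12(\delta-\epsilon_1+\epsilon_2-\epsilon_3),\ \frac12(\delta-\epsilon_1+\epsilon_2+\epsilon_3)$\\
\hline
\end{tabular}
\end{table}

\subsection{The exceptional superalgebras and $\osp(m|2)$}
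Here $\Pi_2$ consists of one root $\alpha$, and $\fm_2$ is $\fsl(2)$ or $\osp(1|2)$. For these two algebras, distinct simple highest weight modules have the same annihilator exactly when their $\rho$-shifted highest weights are opposite and the eigenvalues of $h_\alpha$ are not integers (see Prop.~3.1 of \cite{CMa} for $\osp(1|2)$).

\begin{cor}\label{cor sl2}
Let $\g$ be $\osp(m|2)$ with $m\geq3$, $D(2,1;a)$, $G(3)$ or $F(4)$. For $\lambda\in\h^*$ put $c(\lambda)=(\lambda-\rho_{\fb_1})(h_\alpha)$.
\begin{enumerate}
\item If $c(\lambda)\in\Z$, then $J(\mu)=J(\lambda)$ if and only if $\mu\sim_1\lambda$. The ideals arising in this way are in bijection with $\Prim\UU\fk_1\times\Z$, via $J(\lambda)\mapsto(\Ann L_1(\lambda),c(\lambda))$.
\item If $c(\lambda)\notin\Z$, then $J(\mu)=J(\lambda)$ if and only if $\mu\sim_1\lambda$ or $\mu\sim_1R^{-1}s_\alpha R\lambda$.
\end{enumerate}
\end{cor}

\begin{proof}
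The eigenvalues of $h_\alpha$ on $L(\lambda)$, and hence on $L_2(R\lambda)$, lie in $c(\lambda)+\Z$. So the $\sim_2$-class of $R\lambda$ is $\{R\lambda\}$ in case (1), and $\{R\lambda,s_\alpha R\lambda\}$ in case (2). Apply Theorem \ref{thm main} with $\lambda$ and $\mu$ exchanged. The map in (1) is surjective by Duflo's theorem for $\fk_1$.
\end{proof}

\subsection{The orthosymplectic series}
Write $(y|x)=\sum y_i\delta_i+\sum x_j\epsilon_j$, and normalize the form by $(\epsilon_j,\epsilon_j)=1=-(\delta_i,\delta_i)$. To compute $R(y|x)$, let $i$ run from $n$ down to $1$, and for each $i$ let $j$ run from $1$ to $d$. Whenever the current entries satisfy $y_i+x_j=0$, replace $(y_i,x_j)$ by $(y_i+1,x_j-1)$. For $R^{-1}$, go through the pairs in the opposite order and use $(y_i-1,x_j+1)$.

By Theorem \ref{thm main}, the whole fibre through $(y|x)$ is produced by one pass through the following steps.
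\begin{enumerate}
\item List the $x'$ which give the same primitive ideal of $\UU\fso(m)$ as $x$.
\item For each $x'$, compute $(v|u)=R(y|x')$.
\item For each $v'$ which gives the same primitive ideal of $\UU\fm_2$ as $v$, record $R^{-1}(v'|u)$.
\end{enumerate}

\begin{example}\label{example six}
Let $\g=\osp(5|4)$, so that $\fm_1=\fso(5)$ and $\fm_2=\osp(1|4)$. On weights with entries in $\frac12+\Z$, the fibres for both $\fm_1$ and $\fm_2$ are given by the left cells of the Weyl group of type $B_2$ (see \cite{M2} and Sec.~6 of \cite{CMa} for $\fm_2$). We double all coordinates to avoid fractions. Two of these fibres are then
\[
F=\{(1,1),(1,-1),(-1,1)\},\qquad F'=\{(3,-1),(-1,3),(-1,-3)\}.
\]
The rule for $R$ gives:
\[
\begin{array}{c|c}
2\lambda&2R\lambda\\ \hline
(-1,-1\,|\,1,1)&(1,1\,|\,{-1},-1)\\
(-1,-1\,|\,1,-1)&(-1,3\,|\,{-1},-3)\\
(-1,-1\,|\,{-1},1)&(-1,1\,|\,{-1},-1)\\
(-1,-3\,|\,3,-1)&(3,-1\,|\,{-1},-3)\\
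(-1,-3\,|\,{-1},3)&(1,-1\,|\,{-1},-1)\\
(-1,-3\,|\,{-1},-3)&(-1,-3\,|\,{-1},-3)
\end{array}
\]
The left column is the union of the $\sim_1$-classes $(-1,-1\,|\,F)$ and $(-1,-3\,|\,F')$. The right column is the union of the $\sim_2$-classes $(F\,|\,{-1},-1)$ and $(F'\,|\,{-1},-3)$. The image of each class on the left meets both classes on the right. By Theorem \ref{thm main}, these six weights form one fibre of $J$. Since $2\rho_{\fb_1}=(-1,-3\,|\,3,1)$, the six highest weights are integral, and the fourth of them is $-\epsilon_2$.

In type $B_2$, a fibre of integral weights has one or three elements. For $\gev=\fso(5)\times\fsp(4)$ such a fibre therefore has $1$, $3$ or $9$ elements. So, in contrast with type I, no bijection between the integral highest weights of $\osp(5|4)$ and those of its even part carries fibres to fibres.
\end{example}

\end{document}
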